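# The finiteness length of twin building lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a twin building lattice, for example a Kac–Moody group over $\mathbb F_q$, whose Weyl group is $\kappa$-spherical but not $(\kappa+1)$-spherical. We prove that $G$ is never of type $FP_{2\kappa}(\mathbb Q)$, that it is of type $FP_{2\kappa-1}(\mathbb Q)$ if $q\ge 6$, and that it is of type $F_{2\kappa-1}$ if $q$ exceeds a bound depending only on $\kappa$. The case $\kappa=1$ proves the conjecture that a Kac–Moody group over a finite field with a label $\infty$ in its diagram is not finitely presented. We also prove Abramenko's sphericity conjecture for finite buildings of all types, and compute the unitary cohomology of $G$ below degree $2\kappa$ for sufficiently large $q$.

## 1. Introduction

### Setting

Let $(W,S)$ be a Coxeter system with $S$ finite. A set $J\subseteq S$ is *spherical* if $W_J$ is finite. It is *$n$-spherical* if all its subsets with at most $n$ elements are spherical. For infinite $W$, let $\kappa$ be the largest $n$ such that $S$ is $n$-spherical. Let $\sigma$ be the largest size of a spherical subset.

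Let $\theta_J$ be the largest eigenvalue of the $J\times J$ matrix with zero diagonal and off-diagonal entries $2\cos(\pi/m_{st})$, and put $\theta=\theta_S$. A nonempty set $J$ is spherical exactly when $\theta_J<2$.

Let $(\mathcal C_+,\mathcal C_-,\delta^*)$ be a twin building of type $(W,S)$ whose $s$-panels have $q_s+1$ chambers, where $2\le q_s<\infty$. Put $q=\min q_s$ and $q_{\max}=\max q_s$. Fix opposite chambers $c_\pm$. The *opposite complex* $Y$ is the subcomplex of the simplicial building of $\mathcal C_-$ formed by the chambers opposite $c_+$ and their faces.

Let $G$ act on the twin building by type-preserving automorphisms, transitively on pairs of opposite chambers. Let $B_\pm$ be the stabiliser of $c_\pm$, and assume that $T=B_+\cap B_-$ is finite. This covers minimal Kac–Moody groups over $\mathbb F_q$ and all twin building lattices. In those cases the unipotent subgroup $U_\pm$ has finite index in $B_\pm$.

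A group has *property $[T_k]$* if its cohomology vanishes in degrees $1,\dots,k$ for all unitary representations. It has *property $(T_k)$* if this holds for all unitary representations without nonzero invariant vectors.

### Previous results

For Chevalley groups over $\mathbb F_q[t,t^{-1}]$, which are of affine type, Witzel [Wi] proved that $G$ is of type $F_{2\kappa-1}$ but not $F_{2\kappa}$. This is also a case of the Rank Theorem of Bux–Köhl–Witzel [BKW]. Both proofs use Euclidean geometry.

In general type, $G$ is finitely presented if $\kappa\ge2$ and $q\ge4$ [AM]. Abramenko [Ab96] proved that opposite complexes in sufficiently thick spherical buildings of classical type are spherical, and conjectured this for all types [Ab96, Conjecture 1]. Under thickness assumptions he determined the finiteness length of $B_\pm$ for classical diagrams with $|S|=\kappa+1$; see [Ab04] for $\kappa=2,3$. McCarthy [Mc] extended his filtration and obtained bounds for parabolic subgroups.

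The best general positive results are due to Marchionna [Ma]. Let $S$ be $n$-spherical, with $2\le n\le|S|$, and put $\gamma=2(\sigma-1)\max_{s\ne t}\cos(\pi/m_{st})$.

* If $q/\sqrt{q_{\max}}>\gamma$, with a few small rank-two residues excluded, then $Y$ is $(n-2)$-acyclic over $\mathbb Q$, and $B_\pm$ and $G$ are of type $FP_{n-1}(\mathbb Q)$.
* If moreover the diagram is classical and $q$ exceeds a bound exponential in $\sigma$, then $Y$ is $(n-2)$-connected and these groups are of type $F_{n-1}$.
* If $(q-1)/\sqrt{q_{\max}}>\max(\theta,\gamma)$, then these groups have $[T_{n-1}]$. Failure of $(T_\kappa)$ for $G$ is proved when also $|S|=\kappa+1$ and $q>|S|$.

In the negative direction, Gandini's theorem [Ga] shows that $G$ is not of type $FP_{2\sigma}$; see [AG, §5]. (The exponent is given as $2\sigma-2$ in [Ma, §1.6]. It should read $2\sigma$, as the affine case shows.) It has been conjectured that $G$ is never finitely presented when $\kappa=1$. Abramenko and Gates [AG] proved this for two classes of diagrams.

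### New results

Put $\beta(m)=(2m)^{m^2}$.

**Theorem A.** *Let $W$ be infinite.*

1. *For every $q$, the group $G$ is not of type $FP_{2\kappa}(\mathbb Q)$ and $B_\pm$ is not of type $FP_\kappa(\mathbb Q)$.*
2. *If $q\ge6$, then $G$ is of type $FP_{2\kappa-1}(\mathbb Q)$. If $q\ge4$, then $B_\pm$ is of type $FP_{\kappa-1}(\mathbb Q)$.*
3. *Let $1\le n\le\kappa$. If $q\ge\beta(2n)$, then $G$ is of type $F_{2n-1}$. If $q\ge\beta(n)$, then $B_\pm$ is of type $F_{n-1}$.*

Thus the lower bound $\kappa-1$ for the finiteness length of $G$ is replaced by the exact value $2\kappa-1$. There is no restriction on the diagram, and the thresholds do not depend on $|S|$, $\sigma$ or $q_{\max}$. Part 1 with $\kappa=1$ proves the conjecture considered in [AG].

**Theorem B.** *Let $S$ be $n$-spherical, with $1\le n\le|S|$. Here $W$ may be finite, and no group action is needed.*

1. *If $q\ge4$, then $Y$ is $(n-2)$-acyclic over $\mathbb Q$.*
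2. *If $q\ge\beta(n)$, then $Y$ is $(n-2)$-connected. If all subdiagrams with at most $n$ nodes are classical, then $q\ge2^{2n-1}$ suffices.*

The constant $4$ is optimal, since $Y$ is disconnected for $G_2(\mathbb F_3)$ [Bro]. For finite $W$ and $n=|S|$, part 2 is Abramenko's conjecture for finite buildings, including the types $F_4,E_6,E_7,E_8$.

For $J\subseteq S$, let $N(J)$ be the simplicial complex of spherical subsets of $J$, and let $P_J^\pm$ be the stabiliser of the $J$-residue of $c_\pm$. For a unitary representation $V$ of $G$, let $V_J^\pm$ be the orthogonal complement of $\sum_{J'\supsetneq J}V^{P^\pm_{J'}}$ in $V^{P^\pm_J}$.

**Theorem C.** *Let $W$ be infinite.*

1. *For every $q$, neither $G$ nor $B_\pm$ has $(T_\kappa)$.*
2. *If $\kappa\ge2$ and $q>\theta^2$, then $B_\pm$ has $[T_{\kappa-1}]$.*
3. *If $\kappa\ge2$ and $q-1>\theta\sqrt q$, then for every unitary representation $V$ and all $1\le j\le2\kappa-1$,*
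$$H^j(G,V)\cong\bigoplus_{J\subsetneq S}\widetilde H^{j-1}(N(S\setminus J);\mathbb C)\otimes(V_J^+\oplus V_J^-).$$
*In particular $G$ has $[T_{\kappa-1}]$. If $V^{B_+}=V^{B_-}=0$, then $H^j(G,V)=0$ for all $j<2\kappa$.*

For example, type $E_{10}$ has $\kappa=8$ and $\theta<2.01$. There [Ma] gives $FP_7(\mathbb Q)$ and $[T_7]$ for $q\ge67$. We obtain, for all $q\ge7$, type $FP_{15}(\mathbb Q)$ but not $FP_{16}(\mathbb Q)$, and $[T_7]$ but not $(T_8)$.

The bound $\beta$ is very large, and we have not tried to optimise it. Some thickness assumption is necessary in Theorem A(3), by the examples in [Bi].

### Method

We filter by codistance, following Abels [Abe] and Abramenko [Ab96], but we do so on the product of the two Davis realisations (§3). This reduces the positive results to a statement about finite buildings. We prove that statement by a probabilistic argument (§4) and, rationally, by a spectral argument (§5). The negative results come from square-summable cycles in a minimal non-spherical residue (§6).

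## 2. Codistance as a height function

By symmetry it suffices to treat $B_+$ and $G$. We handle them together, as the cases $e=1$ and $e=2$. Let $S_\pm$ be two copies of $S$.

| | group $\Gamma$ | building $\mathcal C$ | type $(\hat W,\hat S)$ | base chamber $x_0$ | map $f:\mathcal C\to W$ |
|---|---|---|---|---|---|
| $e=1$ | $B_+$ | $\mathcal C_-$ | $(W,S_-)$ | $c_-$ | $\delta^*(c_+,\cdot)$ |
| $e=2$ | $G$ | $\mathcal C_+\times\mathcal C_-$ | $(W\times W,S_+\sqcup S_-)$ | $(c_+,c_-)$ | $\delta^*$ |

Write $\delta$ for the Weyl distance of $\mathcal C$, and $h=\ell\circ f$ for the *height*. For $w\in W$, put $s*w=sw$ if $s\in S_+$ and $s*w=ws$ if $s\in S_-$. Call $s\in\hat S$ a *descent* of $w$ if $\ell(s*w)<\ell(w)$. The twinning axioms [AB, §5.8] give:

**(P)** On each $s$-panel, $f$ takes exactly two values, $w$ and $s*w$, and it takes the longer one exactly once.

The group $\Gamma$ is transitive on each fibre of $f$ [AB, Lemma 6.70]. Suppose $s$ is a descent of $f(x)$. By (P), the stabiliser $\Gamma_x$ equals the stabiliser of the $s$-panel of $x$, and it is transitive on the other $q_s$ chambers $x'$ of that panel. Hence $|\Gamma_x|=q_s|\Gamma_{x'}|$, and by induction
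$$2^{h(x)}\le|\Gamma_x|<\infty.\tag{1}$$

Let $R$ be a residue of type $J\subseteq\hat S$, and write $\operatorname{rk}R=|J|$. By (P), $f(R)$ is a coset or double coset of standard parabolic subgroups. It has a unique shortest element $w_R$, which is its only element with no descent in $J$ [AB, Propositions 2.20 and 2.23]. Put
$$h(R)=\ell(w_R),\qquad R^0=R\cap f^{-1}(w_R),\qquad D(R)=\{\text{descents of }w_R\}.$$
For a residue $Q\subseteq R$ we have $h(Q)\ge h(R)$, and
$$h(Q)=h(R)\iff w_Q=w_R\iff D(Q)\cap J=\emptyset.\tag{2}$$
In that case $Q^0=Q\cap R^0$. By (P), a panel of $R$ that meets $R^0$ has exactly one chamber outside $R^0$.

Let $\Delta(R)$ be the simplicial building of $R$. Its nonempty simplices are the proper residues of $R$. For a set $A\subseteq R$ of chambers, let $\Delta(A)$ be the subcomplex formed by these chambers and their faces. Put
$$O(R)=\Delta(R^0)\subseteq\Delta(R).$$
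The nonempty simplices of $O(R)$ are the residues $Q\subsetneq R$ with $h(Q)=h(R)$. In rank $0$ the complex is empty. For $e=1$ we have $Y=O(\mathcal C)$.

Let $X$ be the order complex of the poset of spherical residues of $\mathcal C$. This is the Davis realisation, and it is contractible [Da, Chapter 18]. Let $X_a$ be the full subcomplex on the residues of height at most $a$. Spherical residues are finite, so $\Gamma$ acts on $X$ with finite stabilisers. It has finitely many orbits of simplices on each $X_a$.

By the Feit–Higman theorem [FH], $m_{st}\in\{2,3,4,6,8,\infty\}$ for all $s\ne t$.

## 3. Reduction to residues of bounded rank

For a simplicial complex $Z$, let $\eta(Z)$ be the supremum of the integers $m\ge0$ such that $Z$ is $(m-2)$-connected. Thus $\eta(\emptyset)=0$ and $\eta(S^{r-1})=r$. Define $\eta_{\mathbb Q}$ in the same way, using reduced rational homology. Both functions are superadditive under joins. **Everything in this section holds, with the same proof, for $\eta_{\mathbb Q}$ in place of $\eta$.**

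**Lemma 1.** *Let $R$ be a residue of type $J$, and let $\mathcal F$ be a nonempty family of subsets of $J$ closed under taking subsets. Let $P$ be the order complex of the residues in $R$ with type in $\mathcal F$, and let $P_0$ be the full subcomplex on those of height $h(R)$. For a vertex $Q\notin P_0$ of type $I$, define the simplicial complex*
$$\mathcal F_Q=\{E\subseteq D(Q)\cap J:\ I\cup E\in\mathcal F\}.$$
*If $\eta(O(Q))+\eta(\mathcal F_Q)\ge m$ for all such $Q$, then $\eta(P_0)\ge\min(m,\eta(P))$.*

*Proof.* Add the vertices outside $P_0$ in lexicographic order of $(h(Q),\operatorname{rk}Q)$. Vertices with the same value are not adjacent. The link of $Q$ in the part already built is the join of two complexes.

The first consists of the $Q'\subsetneq Q$ with $h(Q')=h(Q)$. It is the barycentric subdivision of $O(Q)$.

The second consists of the $Q'\supsetneq Q$ with $h(Q')<h(Q)$. By (2), it is the order complex of the sets $I'\in\mathcal F$ that contain $I$ and meet $D(Q)$. The order-preserving map $I'\mapsto I\cup(I'\cap D(Q))\subseteq I'$ deformation retracts it onto the barycentric subdivision of $\mathcal F_Q$.

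So each step cones off $(m-2)$-connected subcomplexes. This does not change homotopy or homology in degrees at most $m-2$. ∎

Consider the following condition, and its rational version $(L_m^{\mathbb Q})$.

**$(L_m)$** Every spherical residue $Q$ of $\mathcal C$ of rank at most $m$ satisfies $\eta(O(Q))\ge\operatorname{rk}Q$.

**Proposition 2.** *If $(L_m)$ holds and $R$ has $m$-spherical type $J$, then $\eta(O(R))\ge\min(m,|J|)$.*

*Proof.* Use induction on $|J|$. For $|J|\le m$ this is $(L_m)$.

For $|J|>m$, apply Lemma 1 to the family of proper subsets of $J$. Then $P$ and $P_0$ are subdivisions of $\Delta(R)$ and $O(R)$, and $\eta(P)\ge|J|$ by the Solomon–Tits theorem.

Let $Q\notin P_0$ have type $I$. The set $D=D(Q)\cap J$ is nonempty and disjoint from $I$. If $I\cup D\ne J$, then $\mathcal F_Q$ is the full simplex on $D$ and is contractible. Otherwise $\mathcal F_Q$ is the boundary of that simplex, and
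$$\eta(O(Q))+\eta(\mathcal F_Q)\ge\min(m,|I|)+|D|-1\ge\min(m,|J|-1)=m.\qquad∎$$

**Proposition 3.** *If $S$ is $n$-spherical and $(L_{en})$ holds, then $\eta(X_0)\ge en$. Consequently $\Gamma$ is of type $F_{en-1}$, or of type $FP_{en-1}(\mathbb Q)$ in the rational version.*

*Proof.* Apply Lemma 1 to $R=\mathcal C$ and the family of spherical subsets of $\hat S$. Then $P=X$ and $P_0=X_0$.

Let $Q$ be a spherical residue of type $I$ with $w_Q\ne1$. A nontrivial element of $W$ has both a left and a right descent. Hence $D_\epsilon=D(Q)\cap S_\epsilon$ is nonempty for *each* of the $e$ copies $S_\epsilon\subseteq\hat S$.

Put $I_\epsilon=I\cap S_\epsilon$. Then $\mathcal F_Q$ is the join of the $e$ complexes
$$\{E\subseteq D_\epsilon:\ I_\epsilon\cup E\text{ is spherical}\}.$$
Each of these contains every subset of the nonempty set $D_\epsilon$ with at most $n-|I_\epsilon|$ elements, so it has $\eta\ge n-|I_\epsilon|$. Therefore $\eta(\mathcal F_Q)\ge\max(0,en-|I|)$.

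Proposition 2 gives $\eta(O(Q))\ge\min(en,|I|)$. The two bounds add up to $en$, so $\eta(X_0)\ge en$.

Finally, a group acting cocompactly with finite stabilisers on a $(k-1)$-connected complex is of type $F_k$. If the complex is only $(k-1)$-acyclic over $\mathbb Q$, the group is of type $FP_k(\mathbb Q)$ [Br, Propositions 1.1 and 3.1]. ∎

## 4. Sphericity in finite buildings

Coning towards a random chamber is the technique used by Gromov [Gr] and Lubotzky–Meshulam–Mozes [LMM] to prove coboundary expansion of buildings. Here we choose a new cone point for every simplex, so that each choice has only boundedly many constraints.

**Proposition 4.** *Let $R$ be a finite building of rank $r\ge1$ whose Weyl group has order $\omega$, and whose $s$-panels have $q_s+1\ge q+1$ chambers. Let $\Omega\subseteq R$ be a nonempty set such that every panel meeting $\Omega$ has at most one chamber outside $\Omega$. If $q\ge r!\,\omega^{r-1}$, then $\Delta(\Omega)$ is $(r-2)$-connected.*

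*Proof.* Let $[y,x]$ be the set of chambers on minimal galleries from $y$ to $x$. It lies in an apartment, so it has at most $\omega$ elements.

*Step 1. For $y\in\Omega$ and a uniformly random $x\in R$, the probability that $[y,x]\not\subseteq\Omega$ is less than $\omega/q$.*

Condition on $\delta(y,x)=w$. Call $u$ a prefix of $w$ if $\ell(u)+\ell(u^{-1}w)=\ell(w)$. The set $[y,x]$ consists of one chamber $x_u$ with $\delta(y,x_u)=u$ for each prefix $u$.

For each prefix $u\ne1$ choose $s$ with $\ell(us)<\ell(u)$. There is a reduced word for $w$ with initial segments representing $us$ and $u$. The possible $x$ correspond bijectively to the galleries of this type starting at $y$. So, given $x_{us}$, the chamber $x_u$ is uniform among the other $q_s$ chambers of its $s$-panel. Hence
$$\Pr(x_{us}\in\Omega\text{ and }x_u\notin\Omega)\le1/q.$$
If $[y,x]\not\subseteq\Omega$, this event occurs for any shortest $u$ with $x_u\notin\Omega$. There are fewer than $\omega$ prefixes $u\ne1$.

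*Step 2. If $\emptyset\ne A\subseteq\Omega$ and $\omega|A|\le q$, then there is a set $A'$ with $A\subseteq A'\subseteq\Omega$ and $|A'|\le\omega|A|$ such that $\Delta(A')$ is $(r-2)$-connected.*

By Step 1 there is a chamber $x$ with $A':=\bigcup_{y\in A}[y,x]\subseteq\Omega$. Note that $[z,x]\subseteq A'$ for every $z\in A'$. Order $A'$ by nondecreasing distance from $x$.

Suppose a face of $z\in A'$ lies in an earlier chamber. Then $z$ is not the projection of $x$ to the residue of that face. By the gate property, this residue contains a chamber adjacent to $z$ and closer to $x$. That chamber lies in $[z,x]\subseteq A'$. So the face lies in a codimension-one face of $z$ that is shared with an earlier chamber. The order is therefore a shelling, and $\Delta(A')$ is $(r-2)$-connected.

*Step 3.* To each simplex $\tau$ of $\Delta(\Omega)$ with $j\le r-1$ vertices, including the empty simplex, we assign a set $A_\tau\subseteq\Omega$ such that:

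* $\Delta(A_\tau)$ is $(r-2)$-connected and contains $\tau$;
* $A_{\tau'}\subseteq A_\tau$ whenever $\tau'\subseteq\tau$;
* $|A_\tau|\le(j+1)!\,\omega^j$.

Let $A_\emptyset$ consist of one chamber. For $j\ge1$, let $A$ be the union of the sets assigned to the $j$ maximal proper faces of $\tau$, together with one chamber of $\Omega$ containing $\tau$. Then
$$\omega|A|\le\omega\,(j\cdot j!\,\omega^{j-1}+1)\le(j+1)!\,\omega^j\le q,$$
so Step 2 provides $A_\tau=A'$.

Now extend the inclusion of the $(r-2)$-skeleton of $\Delta(\Omega)$ over its cone. Send the cone point into $\Delta(A_\emptyset)$ and, inductively, the cone over $\tau$ into $\Delta(A_\tau)$. This is possible because the boundary of that cone is a sphere of dimension $j-1\le r-2$ already mapped into $\Delta(A_\tau)$. So the inclusion of the $(r-2)$-skeleton is null-homotopic, as required. ∎

**Corollary 5.** *If $q\ge\beta(m)$, then $(L_m)$ holds for both $e=1$ and $e=2$.*

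*Proof.* A finite Coxeter group of rank $r$ with labels in $\{2,3,4,6,8\}$ has order $\omega\le(2r)^r$. For irreducible groups this follows from the classification, and the bound passes to products. Hence $r!\,\omega^{r-1}\le\beta(r)\le\beta(m)$ for $1\le r\le m$. Apply Proposition 4 to $\Omega=Q^0\subseteq Q$. ∎

**Proof of Theorems A(3) and B(2).** Combine Corollary 5 with Propositions 3 and 2.

For the classical case of B(2), take $e=1$. For spherical $Q$, the set $Q^0$ consists of the chambers of $Q$ opposite its unique highest chamber [AB, Lemma 5.149]. Abramenko proved that in a finite building of classical type and rank $r$ with $q\ge2^{2r-1}$, the chambers opposite a given chamber span an $(r-2)$-connected complex [Ab96, Theorem B and §II.8, Corollary 19]. This gives $(L_n)$, and Proposition 2 applies. ∎

Under this classical hypothesis, Proposition 3 also shows that $B_\pm$ is of type $F_{n-1}$. So is $G$, by Brown's criterion applied to the Davis realisation of $\mathcal C_+$.

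## 5. Rational sphericity

For closed subspaces of a Hilbert space, put $\cos(V_1,V_2)=\|P_{V_1}P_{V_2}-P_{V_1\cap V_2}\|$, where $P$ denotes orthogonal projection. We use the following theorem of Grinbaum-Reizis and Oppenheim, which builds on [DJ] and [Ka].

**Decomposition Theorem** [GRO, Theorem 2.6]. *Let $(V_s)_{s\in J}$ be finitely many closed subspaces of a Hilbert space $\mathcal H$. Put $V_\emptyset=\mathcal H$ and*
$$V_I=\bigcap_{s\in I}V_s,\qquad V^I=V_I\cap\Big(\sum_{L\supsetneq I}V_L\Big)^\perp.$$
*Suppose that the matrix with diagonal entries $1$ and off-diagonal entries $-\cos(V_s,V_t)$ is positive definite. Then $V_I=\bigoplus_{L\supseteq I}V^L$ for all $I\subseteq J$. The sum is direct but need not be orthogonal.*

Let $Q$ be a spherical residue of type $\{s,t\}$. The graph $O(Q)$ is bipartite, with degrees $q_s$ and $q_t$. Let $\lambda(Q)$ be its second largest adjacency eigenvalue divided by $\sqrt{q_sq_t}$. If $\lambda(Q)<1$, then $O(Q)$ is connected. In that case $\lambda(Q)$ is the cosine between two subspaces of $\ell^2(Q^0)$: the functions constant on $s$-panels and the functions constant on $t$-panels.

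The interlacing argument in the next lemma goes back to Brouwer [Bro]. For $w_Q=1$, similar estimates appear in [Ma, §§6.4–6.5].

**Lemma 6.** *If $s*w_Q\ne t*w_Q$, then $\lambda(Q)\le2\cos(\pi/m_{st})/\sqrt q$. Otherwise $\lambda(Q)\le1/q$.*

*Proof.* Put $w=w_Q$ and $m=m_{st}$. In the first case, a chamber whose two panels both meet $Q^0$ has $f$-value in $\{w,s*w\}\cap\{w,t*w\}=\{w\}$. So $O(Q)$ is an induced subgraph of the generalised $m$-gon $\Delta(Q)$. By Cauchy interlacing, its second eigenvalue is at most the second eigenvalue $\mu$ of $\Delta(Q)$.

We have $\mu=0$ if $m=2$. For $m\ge3$ we have $\mu^2=q_s+q_t+2\sqrt{q_sq_t}\cos(2\pi/m)$ [FH]. Since $q_s=q_t$ when $m=3$, and $\cos(2\pi/m)\ge0$ when $m\ge4$, it follows that
$$\frac{\mu^2}{q_sq_t}\le\frac{2+2\cos(2\pi/m)}q=\frac{4\cos^2(\pi/m)}q.$$

In the second case, $s$ and $t$ lie in different copies of $S$, so $\Delta(Q)$ is complete bipartite. Also $f(Q)=\{w,s*w\}$. By (P), $O(Q)$ is obtained from $\Delta(Q)$ by deleting a perfect matching. Hence $q_s=q_t$, and the eigenvalues of $O(Q)$ are $\pm q_s$, each simple, and $\pm1$. ∎

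Given $w$ and $s$, at most one $t\ne s$ satisfies $s*w=t*w$, and none does if $e=1$. Suppose that subspaces $(V_s)_{s\in J}$ have cosines obeying the bounds of Lemma 6 for one fixed $w$. Then, for all $\xi\in\mathbb R^J$,
$$\sum_{s\ne t}\cos(V_s,V_t)\,\xi_s\xi_t\le\Big(\frac{\theta_J}{\sqrt q}+\frac{e-1}q\Big)\|\xi\|^2.\tag{3}$$
The Decomposition Theorem applies whenever the bracket is less than $1$.

**Proposition 7.** *Assume $q\ge4$ if $e=1$, and $q\ge6$ if $e=2$. Then $R^0$ is gallery connected for every residue $R$ of $2$-spherical type, and $(L_m^{\mathbb Q})$ holds for all $m$.*

*Proof.* Lemma 6 gives $(L_2)$. By Proposition 2, $O(R)$ is connected whenever $R$ has $2$-spherical type and rank at least $2$. Two chambers of $R^0$ with a common vertex lie in $Q^0$ for a residue $Q$ of smaller rank. Gallery connectedness follows by induction on the rank.

Now let $R$ be spherical, of type $J$ and rank $r\ge1$. Let $\mathcal H=\ell^2(R^0)$, and let $V_s$ be the space of functions constant on the intersections of $s$-panels with $R^0$. By gallery connectedness, $V_I$ is the space of functions on the set of $I$-residues meeting $R^0$.

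The space $\mathcal H$ is the orthogonal sum of the spaces $\ell^2(Q^0)$, taken over the $\{s,t\}$-residues $Q$ meeting $R^0$. This splitting is compatible with $V_s$ and $V_t$, and all these $Q$ have $w_Q=w_R$. So (3) holds. Its bracket is less than $1$, because $\theta_J<2$ and $2/\sqrt q+(e-1)/q\le1$.

Orient simplices by an ordering of the types. The augmented cochain complex of $O(R)$ over $\mathbb C$ is $\bigoplus_{|I|=r-1-j}V_I$ in degree $j$. Its differential is a signed sum of the inclusions $V_I\subseteq V_{I\setminus\{s\}}$.

By the Decomposition Theorem, this complex is a direct sum over $L\subseteq J$. The $L$-summand is $V^L$ tensored with a shift of the augmented cochain complex of the simplex on $L$. It is exact if $L\ne\emptyset$, and it is concentrated in degree $r-1$ if $L=\emptyset$. Hence $\eta_{\mathbb Q}(O(R))\ge r$. ∎

**Theorems A(2) and B(1)** follow from Proposition 7 and the rational versions of Propositions 3 and 2. ∎

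## 6. The upper bound

Let $W$ be infinite. Fix a non-spherical set $M\subseteq S$ with $|M|=\kappa+1$. All its proper subsets are spherical.

**Lemma 8.** $\sum_{w\in W_M}2^{-\ell(w)}<\infty$.

*Proof.* By Lannér's classification [Da, §6.9], $W_M$ is affine or a compact hyperbolic simplex group. Affine groups have polynomial growth. Since the label $5$ does not occur, the remaining cases are the triangle groups and the cyclic diagrams with labels $(3,3,3,4)$, $(3,4,3,4)$ and $(3,3,3,3,4)$.

Let $W_I(y)$ denote the growth series of $W_I$. Steinberg's formula [Da, Chapter 17] is the identity of rational functions
$$\frac1{W_M(1/y)}=F(y):=\sum_{I\subsetneq M}\frac{(-1)^{|I|}}{W_I(y)}.$$
The series $W_M(y)$ has nonnegative coefficients, so its radius of convergence is a pole. It therefore suffices to show that $F(y)>0$ for $y\ge2$. In rank $3$ we have $F(y)>1-3/(1+y)\ge0$.

For a cyclic diagram, let $E$ be the sum of $(1+y)^2/W_I(y)$ over its edges $I$. For $y\ge2$, edges labelled $3$ and $4$ contribute respectively
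$$\frac{1+y}{1+y+y^2}\ge\frac{12}{7y^2},\qquad\frac1{1+y^2}\ge\frac4{5y^2}.$$
So $E>5/y^2$ in rank $4$, and $E>7/y^2$ in rank $5$.

Match each three-vertex path $I'$ with its first edge $I$ in cyclic order. As $I'$ has type $A_3$ or $B_3$, we have $W_{I'}(y)/W_I(y)\ge1+y+y^2+y^3\ge15$. In rank $4$ this gives
$$(1+y)^2F(y)\ge y^2-2y-1+\tfrac{14}{15}E>y^2-2y-1+\frac4{y^2}=(y-2)\Big(y-\frac{y+2}{y^2}\Big)\ge0.$$

In rank $5$ there are five more triples. Each consists of an edge $I$ and an isolated vertex, and has growth series $(1+y)W_I(y)\ge3W_I(y)$. Subsets of size $4$ contribute positively. Hence
$$(1+y)^2F(y)\ge y^2-3y+1+\tfrac35E>y^2-3y+1+\frac4{y^2}=(y-2)\Big(y-1-\frac{y+2}{y^2}\Big)\ge0.\qquad∎$$

Put $d=e\kappa$. Let $\hat M\subseteq\hat S$ be the union of the $e$ copies of $M$. Let $R$ be the $\hat M$-residue of $x_0$, and let $\Gamma_R$ be its stabiliser in $\Gamma$.

We have $f(R)=W_M$. An element of $\Gamma$ that maps one chamber of $R$ into $R$ lies in $\Gamma_R$. Hence $\Gamma_R$ is transitive on each fibre of $f|_R$ and contains $\Gamma_x$ for all $x\in R$. In particular $\Gamma_R$ is infinite, by (1).

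Let $Z\subseteq\ell^2(R)$ be the closed subspace of functions that sum to zero on every panel. Let $Z_a\subseteq Z$ consist of those supported in height at most $a$.

**Lemma 9.** *For every $a$ there is $b$ with $Z_b\not\subseteq Z_a$.*

*Proof.* For $u\in\hat W$, let $q_u$ be the product of the $q_s$ along a reduced word for $u$. This is the number of chambers at Weyl distance $u$ from $x_0$. Consider the Steinberg function (compare [DJ, §6])
$$z_0(x)=(-1)^{\ell(u)}/q_u,\qquad u=\delta(x_0,x),\quad x\in R.$$
It sums to zero on each panel. Its squared norm is $\sum_{u\in\hat W_{\hat M}}1/q_u$, which is finite by Lemma 8. So $z_0\in Z$. It vanishes nowhere, so $z_0\notin Z_a$. It therefore suffices to show that $\bigcup_bZ_b$ is dense in $Z$.

Let $Z'$ be the orthogonal complement of this union in $Z$. For every $b$, restriction is an injective bounded $\Gamma_R$-map $Z'\to\ell^2(R\cap\{h>b\})$.

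We use the von Neumann dimension over $\Gamma_R$ [Lü, §1.1]. It is countably additive, monotone under injective bounded equivariant maps, and zero only on the zero module. It equals $1/|F|$ on $\ell^2(\Gamma_R/F)$ for a finite subgroup $F$. By (1),
$$\dim Z'\le\sum_{w\in W_M,\ \ell(w)>b}2^{-\ell(w)}.$$
The right side tends to $0$ by Lemma 8, so $Z'=0$. ∎

Let $X_R\subseteq X$ be the full subcomplex on the spherical residues contained in $R$. For $e=1$ it is the barycentric subdivision of a $\kappa$-dimensional simplicial building. For $e=2$ it is the barycentric subdivision of a product of two such buildings. In both cases the $d$-cells before subdivision are the chambers of $R$, and the $(d-1)$-cells are its panels.

Orient these cells by their types, and let $[x]$ be the subdivided cell of the chamber $x$. Every $z\in Z_b$ gives an $\ell^2$-cycle
$$c_z=\sum_xz(x)[x]$$
of degree $d$ on $X_R\cap X_b$. Every $d$-simplex of $[x]$ has $x$ as a vertex. So $c_z$ is supported in $X_a$ only if $z\in Z_a$.

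The complex $X$ may have dimension much larger than $d$. We get around this by mapping it to a complex of dimension $d$. For a spherical residue $Q$ of type $I$, let $\pi(Q)$ be the residue of type $I\cup(\hat S\setminus\hat M)$ containing $Q$. Let $\bar X$ be the order complex of all the residues $\pi(Q)$. Then $\pi:X\to\bar X$ is an equivariant simplicial map.

Spherical subsets of $\hat M$ have at most $d$ elements, so $\dim\bar X\le d$. For $Q\subseteq R$ we have $\pi(Q)\cap R=Q$, so $\pi$ embeds $X_R$ in $\bar X$.

Use rational chains. Define
$$p:C_d(X)\to C_d(X_R)$$
by applying $\pi_*$, discarding the simplices outside $\pi(X_R)$, and identifying $\pi(X_R)$ with $X_R$.

**Lemma 10.** *The map $p$ is $\Gamma_R$-equivariant, is the identity on $C_d(X_R)$, and vanishes on boundaries. It maps $C_d(X_a)$ into $C_d(X_R\cap X_a)$.*

*Proof.* The first two claims are clear. The third holds because $C_{d+1}(\bar X)=0$.

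For the last claim, let $Q\subseteq R$ be spherical. Since $w_Q\in W_M$, it has no descent outside $\hat M$. By (2), $h(\pi(Q))=h(Q)$. So $\pi(Q')=\pi(Q)$ implies $h(Q)=h(\pi(Q'))\le h(Q')$. ∎

**Proof of Theorem A(1).** Suppose that $\Gamma$ is of type $FP_d(\mathbb Q)$. The complex $C_*(X)$ is a projective resolution of $\mathbb Q$ over $\mathbb Q\Gamma$. It is therefore homotopy equivalent to a resolution that is finitely generated in degree $d$. So there are an equivariant chain map $\varphi:C_*(X)\to C_*(X)$, an equivariant homotopy $\Psi$, and an integer $a$ with
$$1-\varphi=\partial\Psi+\Psi\partial,\qquad\varphi(C_d(X))\subseteq C_d(X_a).$$
Applying $p$ gives
$$c=p\varphi(c)+p\Psi(\partial c)\qquad\text{for all }c\in C_d(X_R).\tag{4}$$

Fix $b$. The group $\Gamma_R$ acts on $X_R$ with finite stabilisers, and it has finitely many orbits of simplices on $X_R\cap X_b$. On the chains of $X_R\cap X_b$, the maps $p\varphi$, $p\Psi$ and $\partial$ are therefore given by finite matrices over $\mathbb Q\Gamma_R$. So they are bounded for the $\ell^2$-norm, and (4) extends to all $\ell^2$-chains on $X_R\cap X_b$.

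For $z\in Z_b$ we obtain $c_z=p\varphi(c_z)$, which is supported in $X_a$ by Lemma 10. Thus $Z_b\subseteq Z_a$ for every $b$, contradicting Lemma 9. ∎

## 7. Unitary cohomology

In this section chains have complex coefficients. For a unitary representation $V$ of $\Gamma$, the equivariant cochains of $X$ compute $H^*(\Gamma,V)$.

**Proof of Theorem C(1).** Take $e=1$ in §6, so that $d=\kappa$. The whole group $G$ acts on $X$ and $\bar X$. Let $V$ be the $\ell^2$-space on the $d$-simplices of $\bar X$. Each such simplex has exactly one vertex of type $S\setminus M$, and $G$ is transitive on the infinitely many residues of that type. So $V^G=0$.

Let $V'\subseteq V$ be the $B_+$-invariant summand spanned by the $B_+$-orbits that meet $\pi(X_R)$. These orbits are infinite, because the infinite group $\Gamma_R$ acts on $X_R$ with finite stabilisers. So $(V')^{B_+}=0$.

The map $\pi_*:C_d(X)\to V$ is a $G$-equivariant cocycle on an acyclic complex, so it defines a class in $H^d(G,V)$. It suffices to show that the image of this class in $H^d(B_+,V')$ is nonzero.

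Suppose not. Then the $V'$-component of $\pi_*$ equals $\Psi\partial$ for some $B_+$-map $\Psi:C_{d-1}(X)\to V'$. By Lemma 9, choose $b$ and $0\ne z\in Z_b$. Fix a $d$-simplex $\tau$ of $X_R\cap X_b$, and define a $(d-1)$-cochain on $X_R\cap X_b$ by
$$\alpha(\rho)=\langle\Psi\rho,\pi\tau\rangle.$$
There are finitely many $\Gamma_R$-orbits of simplices $\rho$, and $\pi\tau$ has finite stabiliser in $\Gamma_R$. By equivariance, $\alpha$ is therefore square-summable. Its coboundary is the indicator function of $\tau$. Pairing with the $\ell^2$-cycle $c_z$ shows that the coefficient of $\tau$ in $c_z$ is zero. As $\tau$ was arbitrary, $z=0$, a contradiction. ∎

**Proof of Theorem C(2) and C(3).** We apply the method of Dymara–Januszkiewicz [DJ] to $X_0$. In both cases the hypothesis says that $\theta/\sqrt q+(e-1)/q<1$. Since $\theta\ge2$, Proposition 7 applies.

Put $d=e\kappa$. By Proposition 3, the complex of projective modules $C_*(X,X_0)$ is exact in degrees at most $d-1$. Hence restriction
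$$H^j(\Gamma,V)\to H^j_\Gamma(X_0;V)\tag{5}$$
is injective for $j\le d-1$. The right side denotes the cohomology of equivariant cochains.

For $I\subseteq\hat S$, let $Q_I$ be the $I$-residue of $x_0$, and let $\Gamma_I$ be its stabiliser. The group $\Gamma_I$ is transitive on $Q_I^0$, which is gallery connected. So $\Gamma_I$ is generated by $T$ and the groups $\Gamma_{\{s\}}$ with $s\in I$. Put $\mathcal H=V^T$ and $V_s=V^{\Gamma_{\{s\}}}$. Then $V_I=V^{\Gamma_I}$.

The number $\cos(V_s,V_t)$ is the norm on $V$ of a fixed element of the group algebra of the finite group $\Gamma_{\{s,t\}}$. It is at most the norm of that element in the regular representation, which is $\lambda(Q_{\{s,t\}})$. Since $\theta_{\hat S}=\theta$, inequality (3) shows that the Decomposition Theorem applies.

Let $K$ be the order complex of the spherical subsets of $\hat S$, including $\emptyset$. It is a cone, and it is a strict fundamental domain for $\Gamma$ on $X_0$. For $L\subseteq\hat S$, let $K_L$ be the full subcomplex on the sets not contained in $L$. Compatibly with the differentials,
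$$C^j_\Gamma(X_0;V)=\bigoplus_{I_0\subsetneq\dots\subsetneq I_j}V_{I_0}=\bigoplus_{L\subseteq\hat S}V^L\otimes C^j(K,K_L).$$
The map $I\mapsto I\setminus L$ deformation retracts $K_L$ onto the subdivision of $N(\hat S\setminus L)$. So for $j\ge1$,
$$H^j_\Gamma(X_0;V)=\bigoplus_{L\subsetneq\hat S}V^L\otimes\widetilde H^{j-1}(N(\hat S\setminus L)).\tag{6}$$

For nonempty $J\subseteq S$ we have $\eta(N(J))\ge\kappa$. If $\hat S\setminus L$ meets all $e$ copies of $S$, then $N(\hat S\setminus L)$ is a join of $e$ such complexes. The corresponding summand of (6) then vanishes for $j\le d-1$. For $e=1$ this covers all summands, which proves part 2.

For $e=2$, the remaining summands have $L=J\sqcup S_-$ with $J\subsetneq S_+$, or the same with the signs exchanged. In the first case $\Gamma_L=P_J^+$ and $V^L=V_J^+$. It remains to show that these summands lie in the image of (5).

Let $v\in V_J^+$, and let $\alpha\in C^j(K,K_L)$ be a cocycle. Given a simplex $Q_0\subset\dots\subset Q_j$ of $X$ with types $I_0,\dots,I_j$, choose $g\in G$ such that $Q_0$ contains a chamber with first coordinate $gc_+$. Assign to the simplex the value
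$$\alpha(I_0,\dots,I_j)\,gv.$$
This is well defined: if $I_0\subseteq L$, then the coset $gP_J^+$ is determined, and otherwise $\alpha$ vanishes. The resulting cochain is equivariant. It is a cocycle, because one $g$ serves for all faces of a simplex. It restricts to $v\otimes\alpha$ on $X_0$.

This proves the formula in part 3. The two vanishing statements follow from $\eta(N(S\setminus J))\ge\kappa$ and $V_J^\pm\subseteq V^{B_\pm}$. ∎

## References

[Abe] H. Abels, *Finiteness properties of certain arithmetic groups in the function field case*, Israel J. Math. 76 (1991).

[Ab96] P. Abramenko, *Twin Buildings and Applications to S-Arithmetic Groups*, Lecture Notes in Math. 1641, Springer, 1996.

[Ab04] P. Abramenko, *Finiteness properties of groups acting on twin buildings*, in: Groups: Topological, Combinatorial and Arithmetic Aspects, LMS Lecture Note Ser. 311, 2004.

[AB] P. Abramenko, K. S. Brown, *Buildings: Theory and Applications*, Grad. Texts in Math. 248, Springer, 2008.

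[AG] P. Abramenko, Z. Gates, *Finite presentability of Kac–Moody groups over finite fields*, arXiv:1912.05611.

[AM] P. Abramenko, B. Mühlherr, *Présentations de certaines BN-paires jumelées comme sommes amalgamées*, C. R. Acad. Sci. Paris 325 (1997).

[Bi] S. Bischof, *Uncountably many 2-spherical groups of Kac–Moody type of rank 3 over $\mathbb F_2$*, arXiv:2504.17513.

[Bro] A. E. Brouwer, *The complement of a geometric hyperplane in a generalized polygon is usually connected*, in: Finite Geometry and Combinatorics, LMS Lecture Note Ser. 191, 1993.

[Br] K. S. Brown, *Finiteness properties of groups*, J. Pure Appl. Algebra 44 (1987).

[BKW] K.-U. Bux, R. Köhl, S. Witzel, *Higher finiteness properties of reductive arithmetic groups in positive characteristic: the Rank Theorem*, Ann. of Math. 177 (2013).

[Da] M. W. Davis, *The Geometry and Topology of Coxeter Groups*, Princeton Univ. Press, 2008.

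[DJ] J. Dymara, T. Januszkiewicz, *Cohomology of buildings and their automorphism groups*, Invent. Math. 150 (2002).

[FH] W. Feit, G. Higman, *The nonexistence of certain generalized polygons*, J. Algebra 1 (1964).

[Ga] G. Gandini, *Bounding the homological finiteness length*, Bull. Lond. Math. Soc. 44 (2012).

[GRO] Z. Grinbaum-Reizis, I. Oppenheim, *Curvature criterion for vanishing of group cohomology*, Groups Geom. Dyn. 16 (2022); arXiv:1912.05839.

[Gr] M. Gromov, *Singularities, expanders and topology of maps. Part 2*, Geom. Funct. Anal. 20 (2010).

[Ka] M. Kassabov, *Subspace arrangements and property T*, Groups Geom. Dyn. 5 (2011).

[LMM] A. Lubotzky, R. Meshulam, S. Mozes, *Expansion of building-like complexes*, Groups Geom. Dyn. 10 (2016).

[Lü] W. Lück, *$L^2$-Invariants: Theory and Applications to Geometry and K-Theory*, Springer, 2002.

[Ma] B. Marchionna, *Higher properties T and finiteness properties for twin building lattices*, arXiv:2611.10101.

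[Mc] M. McCarthy, *Connectedness Properties of Some Subcomplexes of Twin Buildings and Their Group Theoretic Applications*, thesis, University of Virginia.

[Wi] S. Witzel, *Finiteness properties of Chevalley groups over the ring of (Laurent) polynomials over a finite field*, thesis, TU Darmstadt, 2011; arXiv:1112.2961.
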